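# Optimal Contextual Bandits for Clinical Trials with Many Covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** An early-phase trial must treat its participants well while learning which dose suits whom, often with only a few participants per unknown coefficient. This paper determines the best possible balance between these aims when the sample size is proportional to the number of covariates. Endpoints may be continuous, binary or censored, and effects may be correlated across endpoints and doses. We prove that under every adaptive design the limiting posterior uncertainty solves one matrix integral equation, and that every solution can be matched by a simple design. This identifies the exact frontier between in-trial losses, trial length and final uncertainty. It gives the Bayes risk and, for Gaussian covariates, the minimax risk with exact constants, and shows that an index rule approaches the optimum. Earlier exact bandit results in this regime concern a linear model in which all designs learn equally fast. Here allocation changes what is learned. For Gaussian endpoints we show that Thompson sampling is strictly suboptimal, and we derive the optimal exploration bonus for two arms.

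## 1 Introduction

Dose-ranging trials compare several doses on efficacy and safety. Responses differ between participants, so it is natural to let allocation depend on covariates and on accumulating outcomes. Kanrar et al. (2025) proposed Risk-inclusive Thompson Sampling (RiTS) for this purpose. They found it safer but less efficient than equal randomization, and left open how safety, length and efficiency should be balanced.

Three difficulties stand in the way. (1) Regret bounds with unspecified constants cannot rank reasonable designs. (2) Fixed-dimension asymptotics describe a trial that has already learned its coefficients, whereas a small trial ends while it is still learning them. (3) The Bayes-optimal design solves a dynamic program whose state is the entire posterior.

We address these difficulties by letting the number of covariates $d$ grow with the sample size $Td$. The dynamic program then reduces to a deterministic control problem for a matrix path of fixed size (Theorem 1). Its value is the exact Bayes and minimax risk, and it is approached by minimizing expected loss minus a price for Fisher information (Theorem 2). The lower bounds hold for all designs, however they use the covariates and the history.

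Section 1.1 discusses earlier work. Section 2 gives the framework, the design and the main theorems. Section 3 applies them to Gaussian efficacy and safety endpoints, and Section 4 discusses limitations. Proofs are in Appendix A.

### 1.1 Related Work

**Participant Benefit versus Learning.** Simchi-Levi and Wang (2023) describe the trade-off between regret and estimation error at the level of rates. Qin and Russo (2024) obtain an exact frontier between regret and length without covariates. For contextual bandits, classical guarantees hold up to constant or larger factors (Agrawal and Goyal, 2013; Goldenshluger and Zeevi, 2013).

**Bandits in Proportional Dimension.** The closest results are those of Singhvi et al. (2026) and Manikantan and Bhattacharjee (2026). They study a Gaussian linear bandit with one coefficient vector and fresh random candidate actions. In that model, posterior uncertainty is asymptotically the same for every policy, so greedy selection is Bayes optimal. Our comparison with Thompson sampling in Theorem 3 has a counterpart in their work. With dose-specific coefficients or non-Gaussian endpoints, uncertainty depends on the design and exploration has value. To our knowledge, no exact solution was available in that case.

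**High-dimensional Bayesian Inference.** For independent samples, the optimal errors of generalized linear and multi-index models were established by Barbier et al. (2019) and Aubin et al. (2018). Selected samples were studied by the nonrigorous replica method (Seung et al., 1992; Cui et al., 2020), and for two-stage estimators by Cui and Lu (2026). Our proof borrows the Hamilton–Jacobi viewpoint of Mourrat (2018) and Chen and Xia (2021), the addition of one observation at a time from Reeves and Pfister (2019), and the projection argument of Diaconis and Freedman (1984). Using log-concavity to control overlaps is also established practice (Barbier et al., 2022). The new steps are a Hamilton–Jacobi equation valid along the random path of an arbitrary design, and a comparison argument that turns its solutions back into designs.

## 2 Methods

### 2.1 Framework

There are $K$ arms and $\lfloor Td\rfloor$ participants. We let $d\to\infty$ with everything else fixed. Participant $n$ has covariates $X_n\in\mathbb R^d$ and an unobserved score vector
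$$Z_n=\Theta^\top X_n/\sqrt d\in\mathbb R^p .$$
The columns of $\Theta\in\mathbb R^{d\times p}$ are coefficient vectors, for example one for each arm and endpoint.

A *design* uses $X_n$, the history $\mathcal H_{n-1}$ and external randomization to choose a decision $D_n$ in a compact metric space $\mathcal D$. The arm $A_n$ is drawn from the probability vector $\pi(D_n)$, where $\pi$ is continuous. An endpoint vector $Y_n$ is then observed. The basic example takes $\mathcal D$ to be the probability simplex, or a clipped simplex.

**(A1) Covariates:** The $X_n$ are i.i.d. and independent of $\Theta$. Their coordinates are independent, with mean zero, variance one and uniformly bounded fourth moments.

**(A2) Prior:** The rows of $\Theta$ are i.i.d. $\mathcal N(0,\Lambda)$, with $\Lambda\succ0$.

**(A3) Endpoints:** Given $\Theta$, the past, $X_n$, $D_n$ and $A_n=a$, the endpoint has density $g_a(y\mid Z_n)>0$ with respect to a measure $\nu_a$. The function $\ell_a=\log g_a$ is $C^2$ in $z$, and $-\kappa I\preceq\nabla_z^2\ell_a\preceq0$.

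Condition (A3) covers Gaussian vectors with correlated errors, logistic, probit and multinomial endpoints, and censored log-normal times.

Throughout, $\zeta$ is an independent standard normal vector. Define
$$f_a(y;m,V)=\mathbb E\,g_a(y\mid m+V^{1/2}\zeta),\qquad J_a(m,V)=\int\frac{\nabla_mf_a\,\nabla_mf_a^\top}{f_a}\,d\nu_a .$$
Thus $J_a$ is the Fisher information of arm $a$ for a participant with predicted score $m$ and residual covariance $V$.

**(A4) Informativeness:** Some $b_0\in\mathcal D$, typically equal randomization, satisfies $J_0:=\sum_a\pi_a(b_0)J_a(0,\Lambda)\succ0$.

A *loss* is a continuous, possibly vector-valued function $c(b,z)$ on $\mathcal D\times\mathbb R^p$ with
$$|c(b,z)-c(b,z')|\le C(1+|z|+|z'|)|z-z'|.$$
Its coordinates may be efficacy regret and toxicity. The variance of an augmented inverse propensity weighted pseudo-outcome can be included by placing clipped propensities and bounded predictions in the decision.

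Let $\hat\Theta_n=\mathbb E[\Theta\mid\mathcal H_n]$. We track
$$L^d_{n/d}=\frac1d\sum_{i\le n}c(D_i,Z_i),\qquad V^d_{n/d}=\frac1d\,\mathbb E\big[(\Theta-\hat\Theta_n)^\top(\Theta-\hat\Theta_n)\mid\mathcal H_n\big],$$
interpolated linearly in time and held constant after the last participant. The matrix $V^d_t$ is the error covariance for predicting the scores of a new patient.

### 2.2 Trial Evaluation Using Plans

**Definition 1.** A *plan* $(\mu,V)$ consists of a measurable family of kernels $\mu_t(db\mid m)$ and a continuous, nonincreasing path of positive definite matrices $V_t$, $0\le t\le T$, with $V_0=\Lambda$. Let $M_s\sim\mathcal N(0,\Lambda-V_s)$ and $D_s\sim\mu_s(\cdot\mid M_s)$. For $0\preceq U\preceq V_s$, put
$$\Gamma_s(U)=\mathbb E\sum_a\pi_a(D_s)\,J_a\big(M_s+(V_s-U)^{1/2}\zeta,\,U\big).$$
The cumulative loss of the plan is
$$L_t=\int_0^t\mathbb E\,c(D_s,M_s+V_s^{1/2}\zeta)\,ds .$$
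The plan is *consistent* if
$$\boxed{\;V_t^{-1}=\Lambda^{-1}+\int_0^t\Gamma_s(V_t)\,ds\qquad(0\le t\le T).\;}\tag{1}$$
It is *$\varepsilon$-feasible* if
$$V_t^{-1}\preceq\Lambda^{-1}+\tfrac\varepsilon2J_0+\int_0^t\Gamma_s(V_t)\,ds\qquad(0\le t\le T).\tag{2}$$

Equation (1) has memory. A participant is allocated using the prediction available at time $s$, but the information in their outcome is re-evaluated using the better prediction available at time $t$. For a single arm, (1) reduces to the familiar fixed-point equation for independent samples.

### 2.3 Trial Optimization Using Predicted Scores

**Algorithm 1.** *Input:* $\varepsilon\in(0,T)$ and an $\varepsilon$-feasible plan. Write $Q_s=\Lambda-V_s$. For participant $n$:

1. Draw $t$ uniformly from $((n-1)/d,n/d]$ and set $s=t-\varepsilon$.
2. Compute $m_n=\hat\Theta_{n-1}^\top X_n/\sqrt d$ and $\hat Q=\hat\Theta_{n-1}^\top\hat\Theta_{n-1}/d$.
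3. If $s>0$ and $\hat Q\succ Q_s$, draw
$$\tilde m\sim\mathcal N\big(Q_s\hat Q^{-1}m_n,\ Q_s-Q_s\hat Q^{-1}Q_s\big),\qquad D_n\sim\mu_s(\cdot\mid\tilde m).$$
4. Otherwise set $D_n=b_0$.

The short initial phase puts the trial ahead of the plan. Step 3 blurs each prediction to the accuracy that the plan assumes.

### 2.4 Optimality

**Theorem 1.** *Under (A1)–(A4), the following statements hold.*

- *For every sequence of designs, $(L^d,V^d)$ is tight for uniform convergence on $[0,T]$. Every limit in distribution is almost surely the pair $(L,V)$ of a consistent plan, which may be random.*
- *For every consistent plan, Algorithm 1 with $\varepsilon\to0$ sufficiently slowly satisfies $L^d_T\to L_T$ in probability and $V^d_T\preceq V_T+o_P(1)I$.*

The triples $(T,L_T,V_T)$ of consistent plans therefore trace the exact Pareto frontier between length, losses and final uncertainty. Because convergence is uniform in time, the first statement also covers data-dependent stopping.

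Now let $c$ be scalar. After the trial, a decision $D_+$ is made for a new patient, with scalar loss $c_+$. The total loss is
$$\mathcal L^d=L^d_T+R_+,\qquad R_+=\mathbb E\big[c_+(D_+,Z_+)\mid\Theta,\mathcal H_{\lfloor Td\rfloor}\big].$$
Write $\bar c(b,m,V)=\mathbb E\,c(b,m+V^{1/2}\zeta)$, and similarly $\bar c_+$. The *plug-in rule* chooses $D_+$ to minimize $\bar c_+(b,m,V_T^d)$ at the patient's predicted score $m$. Define
$$P(V)=\mathbb E\min_b\bar c_+\big(b,(\Lambda-V)^{1/2}\zeta,V\big),\qquad v^*=\inf_{\text{consistent plans}}\{L_T+P(V_T)\}.$$

**Theorem 2.** *Under (A1)–(A4), the following statements hold.*

- ***Bayes risk.*** *The infimum $v^*$ is attained, and $\inf_{\rm designs}\mathbb E\mathcal L^d\to v^*$.*
- ***Minimax risk.*** *If the covariates are Gaussian, then*
$$\inf_{\rm designs}\ \sup_{\theta:\ \theta^\top\theta=d\Lambda}\mathbb E_\theta\mathcal L^d\to v^*.$$
- ***Index rule.*** *Let $V$ be the path of an optimal plan. For each $\varepsilon\in(0,T)$ there are a finite positive semidefinite matrix-valued measure $\Psi$ and an $\varepsilon$-feasible plan $(\mu,V)$ whose decisions almost everywhere minimize*
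$$\bar c(b,m,V_s)-\sum_a\pi_a(b)B_a(s,m),\tag{3}$$
*where*
$$B_a(s,m)=\int_{[s,T]}\operatorname{tr}\big\{\mathbb EJ_a(m+(V_s-V_t)^{1/2}\zeta,V_t)\,\Psi(dt)\big\}.$$
*Algorithm 1 with this plan, followed by the plug-in rule, satisfies $\lim_{\varepsilon\to0}\limsup_d\mathbb E\mathcal L^d=v^*$.*

The measure $\Psi$ prices information at each future time. For binary endpoints, $J_a$ varies with the prediction $m$, so the bonus can differ between participants.

## 3 Application to Gaussian Efficacy and Safety Endpoints

Consider the linear model underlying RiTS. Split $z\in\mathbb R^{2K}$ into pairs $z^{(a)}$. The efficacy and safety endpoints of arm $a$ equal an intercept plus $z^{(a)}$ plus $\mathcal N(0,\Sigma_0)$ noise, with $\Sigma_0\succ0$. Let $\Lambda$ be block diagonal with equal blocks $\Lambda_0$.

For $\mathbf w=(w,1-w)^\top$, the utility of arm $a$ is $\alpha_a+\mathbf w^\top z^{(a)}$, where $\alpha_a$ is the weighted intercept. Take $K\ge2$, let $\mathcal D$ be the simplex, let $c$ be utility regret, and set $c_+=0$. Define $v(\tau)\succ0$, $q$ and $\omega$ by
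$$v^{-1}=\Lambda_0^{-1}+\tau(\Sigma_0+v)^{-1},\qquad q(\tau)=\mathbf w^\top\{\Lambda_0-v(\tau)\}\mathbf w,\qquad\omega^2=\mathbf w^\top\Lambda_0\mathbf w .$$
Here RiTS means the unclipped rule that maximizes utility at a draw from the posterior under (A2). Let $\phi$ and $\Phi$ be the standard normal density and distribution function.

**Theorem 3.** *In this model, the following statements hold.*

- *In every consistent plan, $V_t$ is block diagonal with blocks $v(\tau_a(t))$, where $\tau_a(t)=\int_0^t\mathbb E\pi_a(D_s)\,ds$.*
- *Let $E_a$ be the event that $a$ maximizes $\alpha_j+\omega\zeta_j$ over $j$. Put $u_a=\mathbb P(E_a)$ and $k_a=\mathbb E[\zeta_a1_{E_a}]>0$. In the limit, RiTS has $\tau_a(t)=u_at$, and its mean utility at time $t$ is*
$$\sum_a\{u_a\alpha_a+k_a\,q(u_at)/\omega\}.$$
*Another consistent plan has the same path $V$ and the strictly larger mean utility $\sum_a\{u_a\alpha_a+k_a\sqrt{q(u_at)}\}$ at every $t>0$.*
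- *Let $K=2$ and $\Delta=\alpha_2-\alpha_1>0$. Every optimal plan adds a bonus $\beta(t)$ to the predicted utility of arm 1 and assigns the arm with the larger value. With $\tau=\tau_1$ and $r=\{q(\tau)+q(t-\tau)\}^{1/2}$,*
$$\dot\tau=\Phi\Big(\frac{\beta-\Delta}r\Big),\qquad\dot\beta=-\phi\Big(\frac{\beta-\Delta}r\Big)\frac{q'(\tau)-q'(t-\tau)}{2r},\qquad\tau(0)=\beta(T)=0.\tag{4}$$
*The bonus is strictly decreasing, and $0<\beta<\Delta$ on $[0,T)$. Greedy allocation has $\liminf_d\mathbb E\mathcal L^d>v^*$.*
- *If the intercepts are known only to lie in a bounded set, one sequence of designs attains $v^*$ at each of their values.*

By the first statement, once the number of participants per dose is fixed, matching participants to doses costs no predictive accuracy. By the second, RiTS gives up part of this benefit and learns nothing extra in return.

## 4 Discussion

The results give an exact benchmark for the balance between safety, length and learning when the sample size is comparable to the number of coefficients. They also show that a design needs only a few predicted scores per participant to reach it.

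There are several limitations. The outcome model must be correct, whereas the inference of Kanrar et al. (2025) is intended to tolerate mis-specification. The matrix $\Lambda$ is known, the covariates have independent coordinates, and outcomes are observed without delay. We prove no convergence rate, so accuracy at a given $d$ would need to be checked by simulation. Sparse priors are not covered, because the proof relies on log-concavity.

## Appendix A Technical Results

### A.1 Additional Details

Constants $C$ do not depend on $d$, $n$ or the design. Matrix norms are Frobenius norms. We use three published results.

**Fact 1** (Brascamp and Lieb, 1976). If a density is proportional to $e^{-W}$ with $\nabla^2W\succeq\Sigma^{-1}\succ0$, then $\operatorname{var}(f)\le\mathbb E[\nabla f^\top\Sigma\nabla f]$ for locally Lipschitz $f$.

**Fact 2** (Reeves et al., 2018). Let $\Theta$ be square integrable and let $S=\Theta\lambda^{1/2}+W$, where $W$ is an independent standard normal matrix. For $\lambda\succ0$,
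$$\nabla_\lambda I(\Theta;S)=\tfrac12\mathbb E\big[(\Theta-\mathbb E[\Theta\mid S])^\top(\Theta-\mathbb E[\Theta\mid S])\big].$$

**Fact 3** (Luenberger, 1969, Section 8.3). Let $x_0$ minimize an affine function $f$ on a convex set, subject to an affine constraint $\Upsilon(x)\ge0$ in an ordered normed space. Suppose $\Upsilon$ takes a value interior to the positive cone. Then $x_0$ minimizes $f-\Psi\circ\Upsilon$ on the whole set, for some positive continuous linear functional $\Psi$.

For a $p\times p$ matrix $\lambda\succeq0$, introduce the side observation $S$ of Fact 2. **The design never sees $S$.** Put $\hat\Theta_n^\lambda=\mathbb E[\Theta\mid\mathcal H_n,S]$. Let $G_n(\lambda)$ be $1/d$ times the mutual information of $\Theta$ and $S$ under the realized posterior given $\mathcal H_n$, and let
$$\hat V_n(\lambda)=d^{-1}\mathbb E\big[(\Theta-\hat\Theta_n^\lambda)^\top(\Theta-\hat\Theta^\lambda_n)\mid\mathcal H_n\big],\qquad\hat V_n=\hat V_n(0).$$

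Assignment probabilities cancel in Bayes' formula. By (A3), Fact 1 therefore applies with $\Sigma=I_d\otimes\Lambda$ to every posterior $\eta$, with or without $S$. Applying it to exponential tilts shows that $\eta$ is sub-Gaussian. The variational formula for relative entropy then gives
$$\|\operatorname{mean}(\eta')-\operatorname{mean}(\eta)\|^2\le2\|\Lambda\|\,\mathrm{KL}(\eta'\|\eta).\tag{5}$$

For a law $\eta$ on $\mathbb R^p$, let $I_a(\eta)=I(Z;Y)$, where $Z\sim\eta$ and $Y\sim g_a(\cdot\mid Z)$. For $0\preceq U\preceq V$ and $M'\sim\mathcal N(m,V-U)$, define
$$\mathcal I_a(m,V,U)=\mathbb EI_a(\mathcal N(M',U)),\qquad\mathcal J_a(m,V,U)=\mathbb EJ_a(M',U),$$
$$F(b,m,V,U)=\sum_a\pi_a(b)\{\mathcal I_a(m,V,U)-\mathcal I_a(m,V,V)\}.$$

Let $\mathcal K_R$ be the weakly compact set of laws with $\int|z|^4d\eta\le R$. We measure the distance between laws by the $L^1(\mathcal N(0,I))$ distance between their characteristic functions. This metrizes weak convergence on $\mathcal K_R$. For random laws, matrices or numbers, $\approx$ means that the expected distance tends to zero, uniformly over $n$ and designs.

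### A.2 Some Useful Lemmas

**Lemma 1** (One observation).

(a) *We have $I_a(\eta)\le\kappa\operatorname{tr}\operatorname{Cov}(\eta)$. The information density has second moment at most $C(1+\int|z|^4d\eta)$, and $I_a$ is continuous on each $\mathcal K_R$.*

(b) *$J_a$ is continuous, $0\preceq J_a\preceq\kappa I$, and $\mathcal J_a(m,V,U)$ is nonincreasing in $U$.*

(c) *If $U$ and $U+E$ both lie between $0$ and $V$, then*
$$\mathcal I_a(m,V,U+E)-\mathcal I_a(m,V,U)=\tfrac12\int_0^1\operatorname{tr}\{\mathcal J_a(m,V,U+xE)E\}\,dx.$$

**Lemma 2** (Regularity). *The map $\lambda\mapsto\hat V_n(\lambda)$ is nonincreasing, lies between $0$ and $\Lambda$, and is $C$-Lipschitz. The function $G_n$ is $C$-Lipschitz, and $\nabla G_n(\lambda)=\hat V_n(\lambda)/2$ for $\lambda\succ0$. Also $\hat V_0(\lambda)=(\Lambda^{-1}+\lambda)^{-1}$.*

**Lemma 3** (Normal approximation). *Fix $\lambda$. Let $X$ be a new covariate vector with score $Z$, and put $m=\hat\Theta_n^\top X/\sqrt d$ and $m^\lambda=(\hat\Theta_n^\lambda)^\top X/\sqrt d$. Then:*

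(a) *$\hat\Theta_n^\top\hat\Theta_n/d\approx\Lambda-\hat V_n$ and $\operatorname{Law}(m\mid\mathcal H_n)\approx\mathcal N(0,\Lambda-\hat V_n)$.*

(b) *$\operatorname{Law}(Z\mid\mathcal H_n,S,X)\approx\mathcal N(m^\lambda,\hat V_n(\lambda))$.*

(c) *$\operatorname{Law}(m^\lambda\mid\mathcal H_n,X)\approx\mathcal N(m,\hat V_n-\hat V_n(\lambda))$.*

Parts (b) and (c) are conditional on $X$. This is why they survive any allocation rule.

**Lemma 4** (Self-averaging). *For fixed $\lambda$, uniformly in $n\le Td$,*
$$G_n(\lambda)=G_0(\lambda)+\frac1d\sum_{i\le n}F\big(D_i,m_i,\hat V_{i-1},\hat V_{i-1}(\lambda)\big)+o_P(1),\tag{6}$$
$$L^d_{n/d}=\frac1d\sum_{i\le n}\bar c(D_i,m_i,\hat V_{i-1})+o_P(1).\tag{7}$$
*Moreover $R_+\ge P(V^d_T)-o_P(1)$, with equality for the plug-in rule.*

### A.3 Proof of Theorem 1

**Part 1: Passage to the limit.** By Lemma 1, $F$ is bounded and continuous for $V\preceq\Lambda$. By (6), $G$ is therefore asymptotically Lipschitz in $t=n/d$. Lemma 2 gives, for $E\succeq0$,
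$$G_n(\lambda+E)-G_n(\lambda)=\tfrac12\operatorname{tr}\{\hat V_n(\lambda)E\}+O(\|E\|^2).$$
Hence both $G$ and $\hat V$ are asymptotically equicontinuous in $(t,\lambda)$ on compact sets.

Jensen's inequality gives $\mathbb E|m_i|^4\le C$. The occupation measures
$$\rho^d=d^{-1}\sum_i\delta_{(i/d,\,m_i,\,D_i)}$$
are thus tight, and so is $L^d$ by (7). Pass to a jointly convergent subsequence and an almost sure representation. Denote the limits by $G(t,\lambda)$, $V(t,\lambda)$, $\rho$ and $L$, and put $V_t=V(t,0)$. The conclusions of Lemma 2 pass to the limit.

For bounded continuous $\psi$, replacing each summand of $\int\psi\,d\rho^d$ by its conditional mean given $\mathcal H_{i-1}$ causes a martingale error of order $d^{-1/2}$. Lemma 3(a) then identifies the $(t,m)$ marginal of $\rho$. Disintegration gives
$$\rho(dt,dm,db)=dt\;\mathcal N(0,\Lambda-V_t)(dm)\;\mu_t(db\mid m).$$
By (7) and uniform integrability, $L$ is given by the formula in Definition 1.

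The same replacement identifies $\mu$ for specific designs. Suppose decisions at time $t$ are drawn from a kernel $k_t(\cdot\mid m,\hat Q)$. Along a further subsequence, the approximations in Lemma 3(a) hold almost surely for almost every $t$. Dominated convergence gives
$$\mu_t(\cdot\mid m)=k_t(\cdot\mid m,\Lambda-V_t)\tag{8}$$
for almost every $t$ such that $k_t$ is weakly continuous at $(m,\Lambda-V_t)$ for $\mathcal N(0,\Lambda-V_t)$-almost every $m$.

Finally, (6) yields, first on a countable dense set and then for all $\lambda$,
$$G(t,\lambda)=G(0,\lambda)+\int_0^tH_s(V(s,\lambda))\,ds,\qquad H_s(U)=\mathbb EF(D_s,M_s,V_s,U).\tag{9}$$
The expectation is over the variables of Definition 1, with the limit held fixed. By Lemma 1, $H_s$ has the bounded continuous gradient $\Gamma_s/2$ on $\{0\preceq U\preceq V_s\}$.

**Part 2: Characteristics.** Fix a realization, a time $t$ and $\lambda_0\succ0$. Carathéodory's existence theorem gives a solution of
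$$\lambda(s)=\lambda_0+\int_s^t\Gamma_x\big(V(x,\lambda(x))\big)\,dx,\qquad0\le s\le t.$$
Indeed, the integrand is bounded, measurable in time and continuous in $\lambda$. It is positive semidefinite, so $\lambda(s)\succeq\lambda_0$ throughout.

For a small symmetric matrix $E$, put $U_s^E=V(s,\lambda(s)+E)$. Use (9), the joint continuity of $\nabla G=V/2$, and Riemann sums. For almost every $s$, this gives
$$\frac d{ds}G(s,\lambda(s)+E)=H_s(U_s^E)-\tfrac12\operatorname{tr}\{\Gamma_s(U_s^0)U_s^E\}.$$
Subtract the same identity with $E=0$. The right side becomes
$$H_s(U_s^E)-H_s(U_s^0)-\tfrac12\operatorname{tr}\{\Gamma_s(U_s^0)(U_s^E-U_s^0)\}.$$
Since $\|U_s^E-U_s^0\|\le C\|E\|$, this is $o(\|E\|)$ for each $s$ and is bounded by $C\|E\|$. Dominated convergence gives
$$G(t,\lambda_0+E)-G(t,\lambda_0)=G(s,\lambda(s)+E)-G(s,\lambda(s))+o(\|E\|).$$
Comparing gradients, $V(t,\lambda_0)=V(s,\lambda(s))\preceq V_s$ for all $s\le t$. At $s=0$ this reads
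$$V(t,\lambda_0)^{-1}=\Lambda^{-1}+\lambda_0+\int_0^t\Gamma_s(V(t,\lambda_0))\,ds.$$
Letting $\lambda_0\to0$ shows that $V_t$ is nonincreasing, positive definite and satisfies (1). This proves the first statement.

**Part 3: Attainment.** Run Algorithm 1 with fixed $\varepsilon$ and an $\varepsilon$-feasible plan $(\mu,V)$. Let $(\mu',V')$ be any limit, which is consistent by Parts 1 and 2. We claim that
$$V'_{\varepsilon+s}\prec V_s\qquad(0\le s\le T-\varepsilon).\tag{10}$$

Consider a time $s$ at which (10) holds. When $\hat Q\succ Q_s$, the normal law in Step 3 is nondegenerate on the range of $Q_s$. It is thus continuous in total variation as a function of $(m,\hat Q)$, and (8) applies.

Let $M'$ be the limiting prediction. The blurred prediction $\tilde M$ has law $\mathcal N(0,Q_s)$, and its cross-covariance with $M'$ is $Q_s$. Hence $M'-\tilde M\sim\mathcal N(0,V_s-V'_{\varepsilon+s})$ is independent of $\tilde M$ and of the decision. For almost every such $s$, it follows that the loss rate at time $\varepsilon+s$ equals the plan's rate at time $s$, and that
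$$\Gamma'_{\varepsilon+s}(U)=\Gamma_s(U)\qquad\text{for }0\preceq U\preceq V'_{\varepsilon+s}.$$

Suppose (10) first fails at $s_*$, and put $U=V'_{\varepsilon+s_*}$. Then $U\preceq V_{s_*}$, by continuity if $s_*>0$ and because $V_0=\Lambda$ otherwise. Lemma 1(b) gives $\Gamma'_x(U)\succeq J_0$ for $x<\varepsilon$, and $\Gamma_s(U)\succeq\Gamma_s(V_{s_*})$ for $s<s_*$. By (1) and (2),
$$U^{-1}\succeq\Lambda^{-1}+\varepsilon J_0+\int_0^{s_*}\Gamma_s(V_{s_*})\,ds\succ V_{s_*}^{-1}.$$
So (10) holds at $s_*$, a contradiction.

Loss rates are uniformly bounded. Every limit therefore satisfies
$$|L'_T-L_T|\le C\varepsilon,\qquad V'_T\preceq V_{T-\varepsilon}.\tag{11}$$
A consistent plan is $\varepsilon$-feasible for all $\varepsilon$, so a diagonal choice of $\varepsilon$ proves the second statement. ∎

### A.4 Proof of Theorem 2

**Part 1: Bayes risk.** The function $P$ is continuous, and it is nondecreasing by Jensen's inequality. Theorem 1 and Lemma 4 show that every sequence of designs satisfies
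$$\mathcal L^d\ge v^*-o_P(1).\tag{12}$$
Applied diagonally to a minimizing sequence of plans, they also give instances of Algorithm 1 with
$$\mathcal L^d\to v^*\quad\text{in probability}.\tag{13}$$
Any limit of these designs is almost surely an optimal plan. Since $\mathcal L^d$ is bounded in $L^2$, the statement about expectations follows.

**Part 2: Minimax risk.** Put $\Theta'=\Theta(\Theta^\top\Theta/d)^{-1/2}\Lambda^{1/2}$. Then $\Theta'^\top\Theta'=d\Lambda$ and $\|\Theta-\Theta'\|=O_P(1)$. Let $\mathbb P'$ generate the trial from $\Theta'$ instead of $\Theta$. Conditionally on $\Theta$, the chain rule and (14) below give
$$\mathrm{KL}(\mathbb P'\|\mathbb P)\le\tfrac12\kappa T\|\Theta-\Theta'\|^2=O_P(1).$$
Apply the inequality $\mathbb P'(E)\log\{1/\mathbb P(E)\}\le\mathrm{KL}+\log2$ conditionally. It shows that events of vanishing $\mathbb P$-probability have vanishing $\mathbb P'$-probability.

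Evaluating the loss at $\Theta'$ instead of $\Theta$ changes it by $O_P(d^{-1/2})$. Thus (12) and (13) hold when the true parameter is $\Theta'$, and the loss remains bounded in $L^2$. This proves the minimax lower bound.

For Gaussian covariates, the risk of Algorithm 1 with the plug-in rule is invariant under $\theta\mapsto O\theta$ for orthogonal $O$. These maps act transitively on $\{\theta^\top\theta=d\Lambda\}$. The risk is therefore constant on this set, and (13) gives the upper bound.

**Part 3: Index rule.** Keep the optimal path $V$ fixed, and identify each $\mu$ with its occupation measure. These measures share one $(t,m)$ marginal, so they form a convex, weakly compact set. On this set, $L_T$ and each $\int_0^t\Gamma_s(V_t)ds$ are affine and continuous. Hence some $\mu$ minimizes $L_T$ subject to (2).

View (2) as one constraint in the space of continuous symmetric-matrix functions on $[0,T]$. The original optimal plan satisfies it with slack $\varepsilon J_0/2\succ0$. Fact 3 and the Riesz representation theorem give a measure $\Psi$ such that $\mu$ minimizes
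$$L_T-\int\operatorname{tr}\Big\{\int_0^t\Gamma_s(V_t)\,ds\ \Psi(dt)\Big\}$$
without constraints. By Fubini's theorem, this is the integral of (3) against the occupation measure. Comparison with a measurable minimizer of (3) shows that $\mu$ is concentrated on minimizers.

The loss of $\mu$ is at most that of the optimal plan. The risk statement follows from (11), (12) and continuity of $P$. ∎

### A.5 Proof of Theorem 3

**Part 1: Learning curve.** The only nonzero block of $J_a(m,V)$ is $(\Sigma_0+V_{aa})^{-1}$. Thus (1) makes $V_t$ block diagonal, and each block solves the equation defining $v$.

Change coordinates so that $\Sigma_0=I$. The equation expresses $\Lambda_0^{-1}$ as a function of $v$, so the two commute. Their paired eigenvalues $l_j,v_j$ satisfy
$$\tau=1/v_j+1-(1+v_j)/l_j .$$
The right side is strictly decreasing and strictly convex in $v_j$. Hence $v(\tau)$ exists and is unique. Moreover $q$ is smooth, with $q(0)=0$, $q'>0$, $q''<0$ and $q<\omega^2$. Conversely, any measurable allocation shares, with the corresponding path and any kernel having those shares, form a consistent plan.

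**Part 2: RiTS.** Given the history and covariates, a posterior draw of the score has the same law as $Z$. By Lemma 3 and the argument for (8), the limiting sampled utilities have the form $\alpha_a+\omega\zeta_a$, with independent standard normal $\zeta_a$. The shares are therefore $u_a$. Gaussian regression gives
$$\mathbb E[\mathbf w^\top M_t^{(a)}\mid\zeta]=q(u_at)\,\zeta_a/\omega,$$
which yields the first utility formula.

For the second, assign the arm that maximizes $\alpha_a+\omega\,\mathbf w^\top M_t^{(a)}/\sqrt{q(u_at)}$. This rule has the same shares and the stated utility. That utility is larger because $0<q<\omega^2$.

**Part 3: Two arms.** Let $h(u)=\phi(\Phi^{-1}(u))$. This function is strictly concave, with $h'=-\Phi^{-1}$. The predicted utility of arm 1 minus that of arm 2 is $\mathcal N(-\Delta,r^2)$. If arm 1 has share $u$, mean utility is at most $\alpha_2-\Delta u+rh(u)$, with equality only for the threshold rule. An optimal plan therefore uses threshold rules and maximizes
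$$\int_0^T\{rh(u_t)-\Delta u_t\}\,dt,\qquad\dot\tau=u.$$

We have $r^2\ge q(t)\ge t/C$, so $\partial_\tau r=\{q'(\tau)-q'(t-\tau)\}/(2r)$ is bounded. Put $\beta(t)=\int_t^Th(u_s)\,\partial_\tau r\,ds$. Perturb $u$ toward any measurable $\tilde u$ with values in $[0,1]$. Concavity of $h$ and Fubini's theorem give
$$\int_0^T\big[r\{h(\tilde u)-h(u)\}+(\beta-\Delta)(\tilde u-u)\big]\,dt\le0.$$
So $u_t$ maximizes $rh(u)+(\beta-\Delta)u$ for almost every $t$. This proves (4).

Put $x=\beta-\Delta$ and $y=\tau-t/2$. By (4), $\dot y$ has the sign of $x$, $\dot x$ has the sign of $y$, and
$$|\dot x|+|\dot y|\le Ct^{-1/2}(|x|+|y|).$$
In particular, $xy$ is nondecreasing and starts at zero. Suppose $x(t_1)=0$. Then $xy=0$ on $[0,t_1]$, which forces $x\dot y=0$ there, and hence $y(t_1)=0$. Gronwall's inequality gives $x(T)=0$, contradicting $x(T)=-\Delta$.

Thus $x<0$ on $[0,T]$. It follows that $y<0$ and $\dot\beta<0$ on $(0,T]$, which proves the bounds on $\beta$. By (8), every limit of greedy allocation uses bonus zero. Its loss therefore exceeds $v^*$ almost surely, and uniform integrability completes the argument.

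**Part 4: Unknown intercepts.** Randomize $\varepsilon d$ pilot participants equally. Their arm means estimate the intercepts with error $O_P(d^{-1/2})$. Center all later endpoints at these estimates, and otherwise discard the pilot. Run the design in (13) for the nearest point of a fixed finite $\varepsilon$-net of utility intercepts.

Given the pilot and $\Theta$, the centered data have relative entropy $O_P(1)$ from exactly centered data. As in Section A.4, (13) transfers. The pilot and the rounding cost $O(\varepsilon)$, uniformly in the intercepts. Let $\varepsilon\to0$ slowly. ∎

### A.6 Proof of Technical Lemmas

**Proof of Lemma 1.** We drop the index $a$. Integrate the exponential of
$$\ell(y,z+u)\ge\ell(y,z)+u^\top\nabla\ell(y,z)-\kappa|u|^2/2 .$$
This gives $\mathbb E_ze^{u^\top\nabla\ell}\le e^{\kappa|u|^2/2}$. So $\nabla\ell$ has mean zero, covariance at most $\kappa I$, and bounded fourth moment. Consequently
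$$\mathrm{KL}\big(g(\cdot\mid z)\,\|\,g(\cdot\mid z')\big)\le\kappa|z-z'|^2/2.\tag{14}$$

(a) Convexity of relative entropy and (14) bound $I(\eta)$. Let $f$ be the marginal density and $\iota=\log\{g(Y\mid Z)/f(Y)\}$. Since $\mathbb Ee^{-\iota}=1$, we have $\mathbb E\iota_-^2\le2$. Jensen's inequality gives
$$\iota\le\nabla\ell(Y,Z)^\top(Z-\mathbb EZ)+\tfrac\kappa2\int|z-Z|^2\,\eta(dz),$$
which bounds $\mathbb E\iota_+^2$.

If $\eta_j\to\eta$ in $\mathcal K_R$, couple $Z_j\to Z$ almost surely. By (14) and Pinsker's inequality, the conditional and marginal densities converge in $L^1$. The information densities thus converge in measure, and their bounded second moments give convergence of their means.

(b) For fixed $y$, the function $g$ and its first two derivatives grow at most exponentially in $z$. We may therefore differentiate under Gaussian integrals, obtaining $\nabla_mf/f=\mathbb E[\nabla\ell(Y,Z)\mid Y]$. This variable has covariance at most $\kappa I$ and bounded fourth moment. It is continuous in $(m,V)$ for each $y$, and $f$ is continuous in $L^1$. Hence $J$ is continuous.

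Decreasing $U$ amounts to conditioning on a further independent Gaussian summand of $Z$. By Jensen's inequality, this increases the second-moment matrix of the conditional expectation of $\nabla\ell$.

(c) Let $U_x=U+xE$, $M_x\sim\mathcal N(m,V-U_x)$ and $Z\sim\mathcal N(m,V)$. Then
$$\mathcal I(m,V,U_x)=\int\big[\mathbb E(g\log g)(y\mid Z)-\mathbb E(f\log f)(y;M_x,U_x)\big]\,\nu(dy).$$
The first term in brackets does not depend on $x$. We have $\partial_xf=\frac12\operatorname{tr}(E\nabla^2f)$, so Gaussian interpolation gives, for each $y$,
$$\frac d{dx}\mathbb E[f\log f]=\tfrac12\mathbb E\big[(1+\log f)\operatorname{tr}(E\nabla^2f)-\operatorname{tr}\{E\nabla^2(f\log f)\}\big]=-\tfrac12\mathbb E\frac{\nabla f^\top E\nabla f}f.$$
All functions here have at most exponential growth. Integrate over $x$ and $y$, using (b) to justify Fubini's theorem. ∎

**Proof of Lemma 2.** The bound by $\Lambda$ follows from Fact 1, and the gradient from Fact 2. For $E\succeq0$, a side observation at level $\lambda+E$ is equivalent to two independent ones at levels $\lambda$ and $E$. Given the first, the second carries information at most $d\operatorname{tr}(\Lambda E)/2$. Thus
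$$0\le G_n(\lambda+E)-G_n(\lambda)\le\operatorname{tr}(\Lambda E)/2.$$
The difference $\hat V_n(\lambda)-\hat V_n(\lambda+E)$ is $1/d$ times the second-moment matrix of the change in posterior mean. It is positive semidefinite, and (5) bounds its trace by $\|\Lambda\|\operatorname{tr}(\Lambda E)$. For arbitrary $\lambda,\lambda'$, compare both with $\lambda+\|\lambda-\lambda'\|I$. The formula for $\hat V_0$ is Gaussian conjugacy. ∎

**Proof of Lemma 3.** Given $\mathcal H_n$, the pair $(\Theta,W)$ satisfies Fact 1, and $S$ is a $C$-Lipschitz function of it. The map $S\mapsto\hat\Theta_n^\lambda$ is also $C$-Lipschitz, because its Jacobian is a posterior covariance multiplied by $I_d\otimes\lambda^{1/2}$. Hence $(\hat\Theta_n^\lambda)^\top\hat\Theta_n^\lambda/d$ is within $O(d^{-1/2})$ in $L^2$ of its conditional mean given $\mathcal H_n$.

Next, $\Theta^\top\Theta/d$ and all its conditional expectations are within $O(d^{-1/2})$ of $\Lambda$ in $L^2$. It follows that
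$$(\hat\Theta_n^\lambda)^\top\hat\Theta_n^\lambda/d\approx\Lambda-\hat V_n(\lambda).$$

Let $\Xi_1,\Xi_2$ be conditionally independent copies of $\Theta-\hat\Theta_n^\lambda$ given $\mathcal G=\sigma(\mathcal H_n,S)$. By Fact 1, the entries of $\Xi_j^\top\Xi_k/d$ have conditional variance $O(1/d)$. The preceding estimates identify their conditional means, so
$$\Xi_1^\top\Xi_1/d\approx\hat V_n(\lambda),\qquad\Xi_1^\top\Xi_2/d\approx0.\tag{15}$$

For a fixed vector $v\in\mathbb R^d$, Taylor expansion and (A1) give
$$\big|\mathbb Ee^{\mathrm iX^\top v}-e^{-|v|^2/2}\big|\le C\sum_j|v_j|^3.\tag{16}$$
Fix $u\in\mathbb R^p$. By Jensen's inequality, the rows of $\hat\Theta_n$ and $\Xi_j$ have bounded third moments. The expected error in (16) is therefore $O(d^{-1/2})$ for each of
$$v=\hat\Theta_nu/\sqrt d,\qquad v=\Xi_1u/\sqrt d,\qquad v=(\Xi_1-\Xi_2)u/\sqrt d.$$
The first choice proves (a).

Put $\chi=\mathbb E[e^{\mathrm iu^\top(Z-m^\lambda)}\mid\mathcal G,X]$ and $\gamma=e^{-u^\top\hat V_n(\lambda)u/2}$. The other two choices and (15) give $\mathbb E[\chi\mid\mathcal G]\approx\gamma$ and $\mathbb E[|\chi|^2\mid\mathcal G]\approx\gamma^2$. Thus $\mathbb E|\chi-\gamma|^2\to0$, and integration over $u$ proves (b).

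Finally, average (b) over $S$ and compare it with (b) at $\lambda=0$:
$$\gamma\,\mathbb E\big[e^{\mathrm iu^\top m^\lambda}\mid\mathcal H_n,X\big]\approx e^{\mathrm iu^\top m-u^\top\hat V_nu/2}.$$
Since $\gamma\ge e^{-u^\top\Lambda u/2}$, division by $\gamma$ proves (c). ∎

**Proof of Lemma 4.** All laws in Lemma 3 have fourth moments bounded in expectation. We may therefore substitute their normal approximations into any functional that is continuous on each $\mathcal K_R$ and bounded by $C(1+\int|z|^2d\eta)$. The error is $o(1)$ in $L^1$. It is uniform over additional arguments in a compact set, provided the functional is jointly continuous.

*Drift of $G$.* Let $p_n$ be the density of $S$ given $\mathcal H_n$, and let $e_n$ be its entropy. Then $dG_n-e_n$ is constant. Bayes' formula gives
$$\xi_n:=\log\frac{p_n(S)}{p_{n-1}(S)}=\log\frac{p(Y_n\mid\mathcal H_{n-1},S,X_n,A_n)}{p(Y_n\mid\mathcal H_{n-1},X_n,A_n)}.$$
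This is the difference of two information densities of $(Z_n,Y_n)$, one computed without $S$ and one with $S$. By Lemma 1(a), $\mathbb E\xi_n^2\le C$.

Put $\delta_n=\mathbb E[G_n-G_{n-1}\mid\mathcal H_{n-1},X_n,D_n]$. Let $\eta$ and $\eta^S$ be the laws of $Z_n$ given $(\mathcal H_{n-1},X_n)$ and given $(\mathcal H_{n-1},X_n,S)$. Since $D_n$ is conditionally independent of $(\Theta,S)$,
$$d\,\delta_n=\sum_a\pi_a(D_n)\big\{\mathbb E[I_a(\eta^S)\mid\mathcal H_{n-1},X_n]-I_a(\eta)\big\}.$$
Lemma 1(a) gives $\|\delta_n\|_{L^2}\le C/d$. Parts (b) and (c) of Lemma 3 give
$$d\,\delta_n\approx F\big(D_n,m_n,\hat V_{n-1},\hat V_{n-1}(\lambda)\big).$$

*Fluctuations of $G$.* The process $N_n=G_n-G_0-\sum_{i\le n}\delta_i$ is a martingale. Since $\nabla\log p_n(S)=-\mathbb E[W\mid\mathcal H_n,S]$, Fact 1 gives $\|e_n+\log p_n(S)\|_{L^2}\le C\sqrt d$. Together with the bounds on $\xi_i$ and $\delta_i$, this yields
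$$\|N_{n+j}-N_n\|_{L^2}\le C(j+\sqrt d)/d.$$
Split the trial into $O(\sqrt d)$ blocks of length at most $\lceil\sqrt d\rceil$. Block increments are orthogonal, so $\mathbb EN_{\lfloor Td\rfloor}^2\le Cd^{-1/2}$. Doob's inequality proves (6).

*Losses.* Let $R_n(\theta)$ be the average of $c(D_n,\theta^\top X_n/\sqrt d)$ over $X_n$ and the randomization, with $\mathcal H_{n-1}$ fixed. The variables $c(D_n,Z_n)-R_n(\Theta)$ are martingale differences for $\sigma(\Theta,\mathcal H_n)$, with bounded second moments.

The Cauchy–Schwarz inequality gives $\|\nabla R_n(\theta)\|\le Cd^{-1/2}(1+\|\theta\|/\sqrt d)$. By Fact 1, $\mathbb E\operatorname{var}(R_n(\Theta)\mid\mathcal H_{n-1})\le C/d$. Lemma 3(b) at $\lambda=0$ now gives
$$R_n(\Theta)\approx\mathbb E\big[\bar c(D_n,m_n,\hat V_{n-1})\mid\mathcal H_{n-1}\big].$$
A second martingale estimate proves (7).

The last display also holds for the post-trial decision, with $c_+$ in place of $c$. Minimizing over $b$ and applying Lemma 3(a) proves the statement about $R_+$. ∎

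## References

Agrawal, S. and Goyal, N. (2013). Thompson sampling for contextual bandits with linear payoffs. *ICML*.

Aubin, B., Maillard, A., Barbier, J., Krzakala, F., Macris, N. and Zdeborová, L. (2018). The committee machine: Computational to statistical gaps in learning a two-layers neural network. *NeurIPS*.

Barbier, J., Krzakala, F., Macris, N., Miolane, L. and Zdeborová, L. (2019). Optimal errors and phase transitions in high-dimensional generalized linear models. *PNAS* 116.

Barbier, J., Panchenko, D. and Sáenz, M. (2022). Strong replica symmetry for high-dimensional disordered log-concave Gibbs measures. *Information and Inference* 11.

Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *Journal of Functional Analysis* 22.

Chen, H.-B. and Xia, J. (2021). Free energy of multi-layer generalized linear models. arXiv:2108.12615.

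Cui, H. and Lu, Y. M. (2026). Asymptotic theory of iterated empirical risk minimization, with applications to active learning. arXiv:2601.23031.

Cui, H., Saglietti, L. and Zdeborová, L. (2020). Large deviations for the perceptron model and consequences for active learning. arXiv:1912.03927.

Diaconis, P. and Freedman, D. (1984). Asymptotics of graphical projection pursuit. *Annals of Statistics* 12.

Goldenshluger, A. and Zeevi, A. (2013). A linear response bandit problem. *Stochastic Systems* 3.

Kanrar, R., Li, C., Ghodsi, Z. and Gamalo, M. (2025). Risk-inclusive contextual bandits for early phase clinical trials. arXiv:2507.22344.

Luenberger, D. G. (1969). *Optimization by Vector Space Methods*. Wiley.

Manikantan, S. and Bhattacharjee, A. (2026). Adaptive random matrices in Gaussian bandits: Spectral universality and selection-induced outliers. arXiv:2609.30321.

Mourrat, J.-C. (2018). Hamilton–Jacobi equations for mean-field disordered systems. arXiv:1811.01432.

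Qin, C. and Russo, D. (2024). Optimizing adaptive experiments: A unified approach to regret minimization and best-arm identification. arXiv:2402.10592.

Reeves, G. and Pfister, H. D. (2019). The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. *IEEE Transactions on Information Theory* 65.

Reeves, G., Pfister, H. D. and Dytso, A. (2018). Mutual information as a function of matrix SNR for linear Gaussian channels. *IEEE ISIT*.

Seung, H. S., Opper, M. and Sompolinsky, H. (1992). Query by committee. *COLT*.

Simchi-Levi, D. and Wang, C. (2023). Multi-armed bandit experimental design: Online decision-making and adaptive inference. *AISTATS*.

Singhvi, P., Zou, Y. and Bhattacharjee, A. (2026). Exact Bayes regret and asymptotic optimality in high-dimensional Gaussian bandits. arXiv:2609.28718.
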